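\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand\Aut{\operatorname{Aut}}
\newcommand\tp{\operatorname{tp}}
\newcommand\UU{\mathfrak{U}}
\newcommand\pp{\mathfrak{p}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\NN{\mathbb{N}}
\newcommand\KH{\widehat{K}}
\newcommand\uhr{\upharpoonright}

\title[Automatic continuity for homogenizable NIP structures]{Automatic continuity and the small index property for homogenizable NIP structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{small index property, automatic continuity, ample generics, homogenizable structures, NIP}
\subjclass[2020]{03C15, 03C45, 03E15, 20B27, 54H11}

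\begin{document}

\begin{abstract}
We prove that the automorphism group of every NIP structure that is homogeneous in a finite relational language has the small index property and the automatic continuity property. This answers a question of Macpherson for NIP structures. These groups often have no comeager conjugacy class of pairs. We show that every sequence converging to the identity in such a group has a subsequence that lifts, in six factors, to an auxiliary Polish group with ample generics. The lifting theorem is proved for all countable saturated structures satisfying a condition on products of stabilizers of submodels.
\end{abstract}

\maketitle

\section{Introduction}

A Polish group $G$ has the \emph{small index property} if all its subgroups of index less than $2^{\aleph_0}$ are open. It has the \emph{automatic continuity property} if all homomorphisms from $G$ to separable topological groups are continuous. For the automorphism group of an $\omega$-categorical structure, either property implies that the abstract group determines the structure up to bi-interpretability. The main general source of both properties is the presence of \emph{ample generics}, i.e., of a comeager diagonal conjugacy class in each power $G^n$; see Hodges, Hodkinson, Lascar and Shelah \cite{HHLS}, and Kechris and Rosendal \cite{KR}. By results of Ivanov \cite{Iv}, Kechris and Rosendal \cite{KR}, and Malicki \cite{Ma}, this in turn amounts to joint embedding and weak amalgamation for tuples of partial automorphisms.

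Many basic structures are out of reach of this method. There is no comeager conjugacy class of pairs for $(\QQ,<)$ (Hodkinson, see \cite{Tr2}), for the ordered boron tree \cite{KM}, for the dense meet-tree \cite{KRS}, or for the groups of ball-preserving bijections of ordered ultrametric spaces considered in \cite{Ma}. Nevertheless, $\Aut(\QQ,<)$ has the small index property (Truss \cite{Tr1}) and automatic continuity (Rosendal and Solecki \cite{RS}), and results of this kind are known for certain trees and dendrites \cite{DHM,Du}. Their proofs are tailored to the structure at hand. The structures without generic pairs listed above, when presented suitably, are homogeneous in a finite relational language and do not have the independence property. Kaplan, Rzepecki and Siniora \cite{KRS} suggested NIP as the setting for a common treatment of such examples. Macpherson \cite{Mac} asked whether every homogeneous structure in a finite relational language has the small index property.

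In Theorem \ref{th:Main}, we answer Macpherson's question positively for all NIP structures, and we obtain automatic continuity as well. No independence relation, Ramsey expansion, or comeager conjugacy class is assumed. Structures with the independence property are not covered by this theorem. (For one of them, the random poset, the small index property was recently proved by Lupini; see \cite{SP} and the reference given there.)

The proof still goes through ample generics, but in another group. In Section \ref{se:Aux}, we attach to any countable saturated structure $M$ a Polish group with ample generics, whose basic open subgroups are stabilizers of infinite submodels. An open subgroup $K$ of this group maps continuously to $\Aut(M)$. The use of existentially closed tuples of automorphisms of submodels as generics goes back to Lascar and Shelah \cite{LS}, and to Lascar's work on models of arithmetic \cite{La2}. In Theorem \ref{th:Lift}, we give a condition under which every sequence converging to $1$ in $\Aut(M)$ has a subsequence that is a product of boundedly many sequences lifting to conjugates of $K$. The density step is in the spirit of the arguments with products of conjugacy classes due to Lascar \cite{La1}, and Tent and Ziegler \cite{TZ}. Here, however, it has to be carried out for arbitrarily many group elements at once, with a fixed number of factors.

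Finally, in Section \ref{se:NIP}, we verify this condition for homogenizable NIP structures. We show that two models can always be placed so that the tuples of a fixed length from one of them realize finitely many types over the other. This is close to the finiteness of the externally definable Ramsey degrees introduced in \cite{KLM}. Then we prove that three models placed in this way have stabilizers whose product contains an open subgroup. The two inputs from NIP theory are the uniform honest definitions of Chernikov and Simon \cite{CS}, and Simon's finite-cofinite theorem \cite{Si}.

\section{Definitions}

Throughout, $M$ is a countably infinite saturated structure in a countable language, $T$ is its theory, and $G=\Aut(M)$, with the pointwise convergence topology. Every countable $\omega$-categorical structure is saturated. We fix a monster model $\UU \succ M$, and put $\Gamma=\Aut(\UU)$. Except in the phrase `model of' a theory, a \emph{model} is a countable elementary submodel of $\UU$. Pointwise stabilizers are denoted by $G_A$, $\Gamma_A$, etc. We write $a \equiv_A b$ if $a$ and $b$ have the same type over $A$. For a map $h$ defined on $N$, the formula $(N,x) \equiv (hN,y)$ means that $h$, extended by $x \mapsto y$, is elementary. The compact space of $n$-types over $N$ is denoted by $S_n(N)$. The group $\Aut(N)$ acts on it by $hq=\{\varphi(x,hb):\varphi(x,b) \in q\}$.

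We call $M$ \emph{homogenizable} if it has the same $\emptyset$-definable relations as some ultrahomogeneous structure in a finite relational language (compare \cite{Co,Ma}). It is \emph{NIP} if there is no formula $\varphi(x,y)$ with tuples $a_i$, $i \in \NN$, and $b_I$, $I \subseteq \NN$, in $\UU$ such that $\varphi(a_i,b_I)$ holds exactly when $i \in I$. A permutation group is \emph{oligomorphic} if it has finitely many orbits on $k$-tuples for every $k$.

A topological group is \emph{Steinhaus with exponent $k$} if $W^k$ is a neighborhood of $1$ whenever $W$ is a symmetric set containing $1$, and countably many left translates of $W$ cover the group. Steinhaus groups have the automatic continuity property \cite[Proposition 2]{RS}. We will use the following four results.

\begin{fact}[Kechris--Rosendal \cite{KR}; see also {\cite[Theorem 4.5]{BBM}}]
\label{fa:KR}
A Polish group with ample generics has the small index property, and is Steinhaus with exponent $10$.
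\end{fact}

\begin{fact}[Rosendal, see {\cite[Proposition 3.2]{BMT}}]
\label{fa:Ros}
Let a Polish group $H$ act continuously and topologically transitively on a Polish space. Suppose that for every neighborhood $V$ of $1$, every non-empty open set $U$ has a non-empty open subset $U'$ such that $VW_1 \cap W_2 \neq \emptyset$ for all non-empty open $W_1,W_2 \subseteq U'$. Then there is a comeager orbit.
\end{fact}

\begin{fact}[Chernikov--Simon {\cite[Theorem 11]{CS}}]
\label{fa:Honest}
Let $T$ be NIP. For every formula $\varphi(x,y)$ there is a formula $\theta(y,z)$ such that for every tuple $a$ in $\UU$, and every finite $A \subseteq M$, there is a tuple $d$ in $M$ with
\[ \varphi(a,A) \subseteq \theta(M,d) \subseteq \varphi(a,M). \]
\end{fact}

\begin{fact}[Simon {\cite[Theorem 3.30]{Si}}]
\label{fa:FC}
Let $T$ be NIP. Suppose that $I_1+I_2+I_3$ is an indiscernible sequence, $I_1$ and $I_3$ are infinite, and $I_1+I_3$ is indiscernible over $b$. Then for every formula $\varphi(x,y)$, the set of terms of $I_2$ satisfying $\varphi(x,b)$ is finite or cofinite.
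\end{fact}

\section{Submodels and ample generics}
\label{se:Aux}

In this section, $M$ is any countable saturated structure. After naming all definable relations, we can assume that the language is relational, and that $T$ eliminates quantifiers.

By an \emph{object} we mean a countable, possibly empty, structure equipped with an equivalence relation with finitely many classes, called \emph{components}. Each component is required to be a substructure of a model of $T$, and no relation of the language of $M$ holds across components. Embeddings preserve both equivalence and non-equivalence. An \emph{$n$-system} is an object $B$ together with a tuple $\bar h=(h_1,\ldots,h_n)$ of automorphisms of $B$. It is an \emph{amalgamation base} if any two $n$-systems containing it can be amalgamated over it. Allowing several components makes joint embedding automatic: the empty system is an amalgamation base.

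\begin{lemma}
\label{le:Objects}
\begin{enumerate}
\item Objects have the amalgamation property.
\item Let $p_1,\ldots,p_n$ be isomorphisms between substructures of an object $A$. There is an $n$-system $(B,\bar h)$ such that $A \subseteq B$, $p_i \subseteq h_i$, and the components of $B$ are models of $T$. If $p_n$ is an identity map, we can take $h_n=\mathrm{id}$.
\item Every $n$-system is contained in an amalgamation base.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), amalgamate componentwise, using quantifier elimination.

For (2), enlarge each component of $A$ to a copy of $\UU$. Each $p_i$ induces a partial injection of the finite set of components. Extend it to a permutation, and then extend $p_i$ to an automorphism inducing this permutation, choosing the identity if $p_i$ is an identity map. Now pass to a countable elementary substructure containing $A$, and invariant under these automorphisms.

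For (3), fix an $n$-system. Its extensions with no new components are the countable models of a universal theory, in a language with constants for its elements, predicates for its components, and symbols for $h_i^{\pm 1}$. Let $(B,\bar h)$ be a countable existentially closed model of this theory. It is an amalgamation base for the models of this theory \cite[Corollary 8.6.2]{Ho}. In an arbitrary system containing $(B,\bar h)$, the components that miss $B$ form an invariant set, so they can be added to the amalgam disjointly.
\end{proof}

Take a copy of $M$ with universe $\NN$, and fix a countable elementary substructure $\mathcal{E}$ of the hereditarily countable sets which contains this copy. We call the elements of $\mathcal{E}$ \emph{coded}. By elementarity, coded maps are closed under composition, inversion, and restriction to coded sets, and the witnesses in Lemma \ref{le:Objects} can be chosen coded whenever the data are coded. Likewise, coded extensions of a coded amalgamation base have a coded amalgam.

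There are only countably many coded sets, so Lemma \ref{le:Objects}(1) and the usual bookkeeping give a chain $A_0 \subseteq A_1 \subseteq \cdots$ of coded objects with the following property:
\begin{itemize}
\item[$(*)$] if $C \subseteq B$ are coded objects, then every coded embedding $C \to A_s$ extends to a coded embedding $B \to A_t$, for some $t$.
\end{itemize}
Put $\Omega=\bigcup_s A_s$. A set is \emph{small} if it is a coded subset of some $A_s$. A map is \emph{small} if it is a coded isomorphism between small sets, and a system is \emph{small} if its automorphisms are small maps. Let $\KH$ be the group of all automorphisms $g$ of $\Omega$ such that $g \uhr A_s$ and $g^{-1} \uhr A_s$ are small for every $s$. A back-and-forth argument using $(*)$ shows that every small map extends to an element of $\KH$.

We topologize $\KH$ by taking the subgroups $\KH_A$, for small $A$, as a basis at the identity. This family is invariant under conjugation, and each of its members has countable index. If $(g_j)$ and $(g_j^{-1})$ are both Cauchy for the left uniformity, then their restrictions to each $A_s$ are eventually constant, so $(g_j)$ converges in $\KH$. Hence $\KH$ is a Polish group.

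For a small $n$-system $(B,\bar h)$, put
\[ [B,\bar h]=\{\bar g \in \KH^n: h_i \subseteq g_i \text{ for } i \leq n\}. \]
This is a non-empty open set. By Lemma \ref{le:Objects}(2) and $(*)$, every non-empty open subset of $\KH^n$ contains a set of this form, where $B$ contains any prescribed small set.

\begin{proposition}
\label{pr:Ample}
The group $\KH$ has ample generics.
\end{proposition}

\begin{proof}
We apply Fact \ref{fa:Ros} to the diagonal conjugation action on $\KH^n$. Let $A$ be small, and let $U \subseteq \KH^n$ be non-empty and open. By Lemma \ref{le:Objects}(3) and $(*)$, there is a small amalgamation base $(B,\bar h)$ with $A \subseteq B$, and $[B,\bar h] \subseteq U$.

Any two non-empty open subsets of $[B,\bar h]$ contain sets $[B_1,\bar h^1]$ and $[B_2,\bar h^2]$, respectively, where both systems extend $(B,\bar h)$. Take a coded amalgam $(C,\bar k)$ of these systems over $(B,\bar h)$. By $(*)$, we can assume that it is small, and that it contains $(B_1,\bar h^1)$. The embedding of $B_2$ into $C$ extends to some $v \in \KH_B \leq \KH_A$, and
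\[ [C,\bar k] \subseteq [B_1,\bar h^1] \cap v[B_2,\bar h^2]v^{-1}. \]
The same argument with $B=\emptyset$ shows that the action is topologically transitive.
\end{proof}

By $(*)$ and the saturation of $M$, every component of $\Omega$ is back-and-forth equivalent, and hence isomorphic, to $M$. We identify one component with $M$. Its setwise stabilizer $K$ is an open subgroup of $\KH$, and restriction defines a continuous homomorphism
\[ \pi:K \to G. \]
For $f \in G$, put $\pi^f(k)=f\pi(k)f^{-1}$. Passing from $\pi$ to $\pi^f$ only changes the identification, so the next lemma holds for every $\pi^f$ as well.

\begin{lemma}
\label{le:Realize}
Let $O \subseteq K^n$ be non-empty and open, and let $X \subseteq M$ be finite. There are a model $N$ containing $X$, and $h_1,\ldots,h_n \in \Aut(N)$, with the following property. Suppose that $x_i,y_i$ are finite tuples in $M$, and that for some $\alpha \in \Gamma_X$,
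\[ (N,\alpha x_i) \equiv (h_iN,\alpha y_i) \quad \text{for all } i \leq n. \]
Then there are $f \in G_X$ and $\bar k \in O$ such that $\pi^f(k_i)(x_i)=y_i$ for all $i \leq n$.

If $O$ contains a tuple whose last coordinate is $1$, we can take $h_n=\mathrm{id}$.
\end{lemma}

\begin{proof}
Choose $[B,\bar h] \subseteq O$ so that $B$ meets $M$, contains $X$, and its components are models of $T$. In the last case of the lemma, Lemma \ref{le:Objects}(2) allows us to take $h_n=\mathrm{id}$. Put $N=B \cap M$. It is invariant under all $h_i$, because $O \subseteq K^n$.

The hypothesis provides a countable substructure $N' \supseteq N$ of a model of $T$, and tuples $\bar x',\bar y'$ in $N'$, such that $\bar x'\bar y'$ and $\bar x\bar y$ have the same type over $X$, and $(N,x_i') \equiv (h_iN,y_i')$ for all $i$. The parameters of this statement are coded, so $N'$ can be chosen coded. Replace the component $N$ of $B$ with $N'$, and use $(*)$ to embed the resulting object into $\Omega$ over $B$. Thus we can assume that $\bar x',\bar y'$ are tuples in $M$.

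Now $h_i \cup (x_i' \mapsto y_i')$ is a small map, so it extends to some $k_i \in \KH$, and $\bar k \in O$. Any $f \in G_X$ sending $\bar x'\bar y'$ to $\bar x\bar y$ is as required.
\end{proof}

\section{Products of stabilizers and automatic continuity}

A $\Gamma$-invariant binary relation $\perp$ on the set of models will be called a \emph{transversality relation of length $m$} if
\begin{enumerate}
\item[(T1)] for all models $N,N'$, and every finite $X \subseteq N \cap N'$, there is $\alpha \in \Gamma_X$ such that $N \perp \alpha N'$,
\item[(T2)] whenever $P_1 \perp P_2 \perp \cdots \perp P_m$, there is a finite $Y \subseteq \UU$ such that
\[ \Gamma_Y \subseteq \Gamma_{P_m} \cdots \Gamma_{P_2}\Gamma_{P_1}. \]
\end{enumerate}
We stress that models are regarded here as sets, with no enumerations attached.

Consider the Polish spaces $E_n=G^m \times (K^m)^n$, and the continuous maps $w_n:E_n \to G^n$ given by
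\[ w_n(\bar f,\bar k_1,\ldots,\bar k_n)=\big( \pi^{f_m}(k_{m,i}) \cdots \pi^{f_1}(k_{1,i}) \big)_{i \leq n}, \]
where $\bar k_i=(k_{1,i},\ldots,k_{m,i})$. Note that the conjugators $f_j$ are shared by all $n$ coordinates.

\begin{proposition}
\label{pr:Dense}
Suppose that there is a transversality relation of length $m$. Let $n \geq 1$, and let $O \subseteq E_n$ be an open set containing a point with $\bar k_n=(1,\ldots,1)$. Then the closure of $w_n(O)$ contains a set $W \times V$, where $W \subseteq G^{n-1}$ is non-empty and open, and $V$ is an open subgroup of $G$.
\end{proposition}

\begin{proof}
We can assume that $O$ consists of all points whose $j$-th conjugator lies in $G_Xf_j$, and such that $(k_{j,i})_{i \leq n} \in O_j$, for $j \leq m$. Here $X \subseteq M$ is finite, $f_j \in G$, and $O_j \subseteq K^n$ is an open set containing a tuple whose last coordinate is $1$. Apply Lemma \ref{le:Realize} to $\pi^{f_j}$, $O_j$ and $X$, to get models $N_j$, and automorphisms $h_{j,i}$ of $N_j$, with $h_{j,n}=\mathrm{id}$.

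Using (T1) repeatedly, find $\alpha_j \in \Gamma_X$ such that the models $N_j'=\alpha_jN_j$ satisfy $N_1' \perp \cdots \perp N_m'$. Extend $\alpha_jh_{j,i}\alpha_j^{-1} \in \Aut(N_j')$ to $t_{j,i} \in \Gamma$, taking $t_{j,n}=1$.

Fix $i \leq n$. Put $s_1=1$, $s_{j+1}=t_{j,i}s_j$, and $P_j=s_j^{-1}N_j'$. As $t_{j,i}$ maps $N_j'$ onto itself, we also have $P_j=s_{j+1}^{-1}N_j'$. Hence $(P_j,P_{j+1})$ is the image of $(N_j',N_{j+1}')$ under $s_{j+1}^{-1}$, and so $P_1 \perp \cdots \perp P_m$. Moreover, $t_{j,i}\Gamma_{N_j'}=s_{j+1}\Gamma_{P_j}s_j^{-1}$. Writing $t_i=s_{m+1}$, we get from (T2) a finite set $Y_i$ such that
\begin{equation}
\label{eq:Prod}
t_i\Gamma_{Y_i} \subseteq t_i\Gamma_{P_m} \cdots \Gamma_{P_1}=(t_{m,i}\Gamma_{N_m'}) \cdots (t_{1,i}\Gamma_{N_1'}).
\end{equation}

Since $M$ is saturated, some $\beta \in \Gamma_X$ moves all the finite sets $Y_i \cup t_iY_i$ into $M$. Replacing $\alpha_j$, $t_{j,i}$, $Y_i$ with $\beta\alpha_j$, $\beta t_{j,i}\beta^{-1}$, $\beta Y_i$, we can assume that these sets are contained in $M$. Then
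\[ W_i=\{g \in G: g \uhr Y_i=t_i \uhr Y_i\} \]
is non-empty and open, and $W_n=G_{Y_n}$ because $t_n=1$. It remains to prove that $W_1 \times \cdots \times W_n$ is contained in the closure of $w_n(O)$.

Fix $g_i \in W_i$, $i \leq n$, and a finite tuple $x$ in $M$. By \eqref{eq:Prod}, an extension of $g_i$ to $\UU$ can be written as $u_{m,i} \cdots u_{1,i}$, with $u_{j,i} \in t_{j,i}\Gamma_{N_j'}$. Put $x_{0,i}=x$, and $x_{j,i}=u_{j,i}(x_{j-1,i})$. Then $x_{m,i}=g_i(x)$, and
\[ (N_j',x_{j-1,i}) \equiv (t_{j,i}N_j',x_{j,i}). \]
Choose $\gamma \in \Gamma$ that fixes $X$, $x$ and all $g_i(x)$ pointwise, and moves all $x_{j,i}$ into $M$. For each $j$, the tuples $\gamma x_{j-1,i}$ and $\gamma x_{j,i}$, $i \leq n$, satisfy the hypothesis of Lemma \ref{le:Realize}, with $\alpha=\alpha_j^{-1}\gamma^{-1}$. So there are $f_j' \in G_Xf_j$, and $(k_{j,i})_{i \leq n} \in O_j$, such that
\[ \pi^{f_j'}(k_{j,i})(\gamma x_{j-1,i})=\gamma x_{j,i} \quad \text{for all } i \leq n. \]
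These elements form a point of $O$ whose image under $w_n$ agrees with $(g_1,\ldots,g_n)$ on $x$.
\end{proof}

\begin{theorem}
\label{th:Lift}
Let $M$ be a countable saturated structure with a transversality relation of length $m$. For every sequence $g_n \to 1$ in $G$, there are a subsequence $(g_{n_i})$, elements $f_1,\ldots,f_{2m} \in G$, and sequences $(k_{j,i})_{i}$ converging to $1$ in $K$, for $j \leq 2m$, such that
\[ g_{n_i}=\pi^{f_1}(k_{1,i}) \cdots \pi^{f_{2m}}(k_{2m,i}) \quad \text{for all } i. \]
\end{theorem}

\begin{proof}
Fix complete metrics on $G$ and $K$, and equip each $E_s$ with the maximum metric. Let $U_1 \supseteq U_2 \supseteq \cdots$ be a basis of open neighborhoods of $1$ in $K$. For $O \subseteq E_s$, let $I(O)$ be the interior of the closure of $w_s(O)$. We construct $n_1<n_2<\cdots$, and non-empty open sets $O_s,O_s' \subseteq E_s$, so that, with $\bar g_s=(g_{n_1},\ldots,g_{n_s})$,
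\begin{enumerate}
\item $I(O_s) \cap \bar g_sI(O_s') \neq \emptyset$,
\item $O_{s+1}=Q_s \times U_{s+1}^m$, where $Q_s$ is open, has diameter less than $2^{-s}$, and its closure is contained in $O_s$; and similarly for $O'_{s+1}$.
\end{enumerate}

Start with $O_0=O_0'=G^m$; the space $G^0$ is a point. Suppose that $O_s$, $O_s'$ are given, and let $W$ be the intersection in (1). The open set $O_s \cap w_s^{-1}(W)$ is non-empty, so we can choose $Q_s$ inside it, as in (2). By Proposition \ref{pr:Dense}, $I(O_{s+1})$ contains a set $W_1 \times V$, with $W_1$ non-empty and open, and $V$ an open subgroup. As $W_1$ is contained in the closure of $W$, we can shrink it so that $W_1 \subseteq W$.

Then $\bar g_s^{-1}W_1 \subseteq I(O_s')$, so we can repeat this argument for $O_s'$ and $\bar g_s^{-1}W_1$. We obtain $O_{s+1}'$ such that $I(O_{s+1}')$ contains a set $W_1' \times V'$, where $V'$ is an open subgroup, and $\emptyset \neq W_1' \subseteq \bar g_s^{-1}W_1$. Finally, pick $n_{s+1}$, larger than the previous indices, with $g_{n_{s+1}} \in V$. Then
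\[ \bar g_sW_1' \times \{g_{n_{s+1}}\} \subseteq (W_1 \times V) \cap \bar g_{s+1}(W_1' \times V'), \]
so (1) holds for $s+1$.

By (2), there is a unique point $(\bar f,\bar k_1,\bar k_2,\ldots)$ whose initial segments belong to the sets $O_s$, and a unique such point $(\bar f',\bar k_1',\bar k_2',\ldots)$ for the sets $O_s'$. We have $\bar k_i,\bar k_i' \in U_i^m$. Put
\[ a_i=\pi^{f_m}(k_{m,i}) \cdots \pi^{f_1}(k_{1,i}), \]
and define $a_i'$ analogously. By (2) and continuity, for a fixed $i$, the $i$-th projections of $I(O_s)$ and $I(O_s')$ shrink to $a_i$ and $a_i'$, respectively, as $s \to \infty$. Hence (1) gives $g_{n_i}=a_i(a_i')^{-1}$, which is a product of the required form.
\end{proof}

\begin{corollary}
\label{co:Criterion}
Let $M$ be a countable saturated structure with a transversality relation of length $m$. Then $\Aut(M)$ has the small index property, is Steinhaus with exponent $40m$, and has the automatic continuity property.
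\end{corollary}

\begin{proof}
Recall that $K$ is open, and so of countable index, in $\KH$, and that Fact \ref{fa:KR} applies to $\KH$ by Proposition \ref{pr:Ample}.

Let $H \leq G$ have index less than $2^{\aleph_0}$. For each $f \in G$, the preimage of $H$ under $\pi^f$ has index less than $2^{\aleph_0}$ in $\KH$, so it is open. By Theorem \ref{th:Lift}, every sequence converging to $1$ in $G$ has a term in $H$. Thus $H$ is open.

Now let $W \ni 1$ be a symmetric subset of $G$ with countably many left translates covering $G$. Fix $f \in G$, and let $W' \subseteq K$ be the preimage of $W^2$ under $\pi^f$. If $\pi^f(k)$ and $\pi^f(k')$ lie in the same left translate of $W$, then $k^{-1}k' \in W'$. So countably many left translates of $W'$ cover $K$, and hence also $\KH$. Therefore $(W')^{10}$ is a neighborhood of $1$, and $\pi^f$ maps it into $W^{20}$. By Theorem \ref{th:Lift}, every sequence converging to $1$ in $G$ has a term in $W^{40m}$. Thus $W^{40m}$ is a neighborhood of $1$.
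\end{proof}

\section{Homogenizable NIP structures}
\label{se:NIP}

In this section, $M$ is NIP, and ultrahomogeneous in a finite relational language whose arities are bounded by $r \geq 2$. Then $T$ is $\omega$-categorical, and it eliminates quantifiers. In particular, every model is isomorphic to $M$, so the lemmas below apply to all models. Also, the type of a pair of tuples $(c,b)$ is determined by the types of the pairs $(c_0,b_0)$, where $c_0$ and $b_0$ are $r$-tuples, with repetitions allowed, taken from $c$ and $b$, respectively.

For models $N,N'$, we write $N \perp N'$ if the tuples in $N^r$ realize only finitely many types over $N'$. This relation is $\Gamma$-invariant. It is also symmetric. Indeed, let $a_1,\ldots,a_l \in N^r$ represent all these types. If $b,b' \in (N')^r$ have the same type over $a_1,\ldots,a_l$, then for every $a \in N^r$, and a suitable $j$,
\[ (a,b) \equiv (a_j,b) \equiv (a_j,b') \equiv (a,b'), \]
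so $b \equiv_N b'$; and there are finitely many $r$-types over a finite set. We are going to show that $\perp$ is a transversality relation of length $3$.

\begin{lemma}
\label{le:Closures}
Let $H \leq G$ be oligomorphic. For every $n$, there are only finitely many closures of $H$-orbits in $S_n(M)$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the finite set of atomic and negated atomic formulas $\varphi(x,y)$ with $|x|=n$, $|y|=r$. For $\varphi \in \Delta$, let $\theta_\varphi(y,z)$ be given by Fact \ref{fa:Honest}. By concatenating parameters, we can use the same $z$ for all $\varphi$. Let us say that a tuple $d \in M^{|z|}$ is \emph{honest} for $q \in S_n(M)$ if $\theta_\varphi(b,d)$ implies $\varphi(x,b) \in q$, for all $\varphi \in \Delta$, $b \in M^r$. Say that $d$ \emph{decides} $A \subseteq M$ if $\theta_\varphi(b,d) \vee \theta_{\neg\varphi}(b,d)$ holds for all atomic $\varphi \in \Delta$, and $b \in A^r$.

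By Fact \ref{fa:Honest}, for every $q$, and finite $A$, some $d$ is honest for $q$, and decides $A$. There are finitely many $H$-orbits in $M^{|z|}$, so one orbit $D(q)$ contains such a tuple for every finite $A$. We claim that $D(q)$ determines $\overline{Hq}$.

Suppose that $D(q)=D(q')$, and fix a non-empty finite $A$. Let $d \in D(q)$ be honest for $q$ and decide $A$, and let $d' \in D(q)$ be honest for $q'$. Take $h \in H$ with $hd'=d$. Then $d$ is honest for both $q$ and $hq'$, so these types agree over $A$. Hence $q \in \overline{Hq'}$, and, symmetrically, $q' \in \overline{Hq}$.
\end{proof}

\begin{lemma}
\label{le:Oligo}
For every $q \in S_n(M)$ there is $q' \in S_n(M)$ such that $\overline{Gq'}=\overline{Gq}$, and the stabilizer of $q'$ in $G$ is oligomorphic.
\end{lemma}

\begin{proof}
Put $Z=\overline{Gq}$. For discrete $M$, the space $Z \times M^k$ embeds equivariantly into $S_{n+k}(M)$, by letting the last $k$ variables be realized in $M$. So, by Lemma \ref{le:Closures}, there are finitely many orbit closures in $Z \times M^k$. For each such closure $C$, and each $a \in M^k$, the set $\{p \in Z:(p,a) \in C\}$ is closed, so it has a nowhere dense boundary in $Z$. By the Baire category theorem, there is $q' \in Z$ which has a dense orbit in $Z$, and avoids all these boundaries, for all $k$. Let $C(a)$ denote the closure of the orbit of $(q',a)$. Then $(q',a)$ is an interior point of $C(a)$, for every tuple $a$.

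Write $a \sim b$ if $C(a)=C(b)$. In this case, for every neighborhood $W$ of $q'$ in $Z$ there is $g \in G$ such that $gb=a$, and $gq' \in W$. In particular, the map $b \mapsto a$ is elementary, and it sends the restriction of $q'$ to $b$ to the restriction of $q'$ to $a$.

Let $a \sim b$, and $c \in M$. Choose $W$ so that $W \times \{ac\} \subseteq C(ac)$, take $g$ as above, and put $d=g^{-1}c$. Then $g(q',bd) \in C(ac)$, so $C(bd) \subseteq C(ac)$. As $C(bd)$ has a non-empty interior, it meets the orbit of $(q',ac)$, which is dense in $C(ac)$. Hence $ac \sim bd$.

Thus $\sim$ is a back-and-forth system, and equivalent tuples lie in the same orbit of the stabilizer of $q'$. There are finitely many $\sim$-classes in each $M^k$.
\end{proof}

\begin{lemma}
\label{le:Type}
Let $N$ be a model, and let $H \leq \Aut(N)$ be oligomorphic. There is a complete type $\pp$ over $\UU$, in variables $(x_c)_{c \in N}$, such that
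\begin{enumerate}
\item $\pp$ is finitely satisfiable in the set of tuples $\{(hc)_{c \in N}:h \in H\}$,
\item there are only finitely many distinct types among the restrictions $\pp_c$ of $\pp$ to the variables indexed by $c \in N^r$, regarded as elements of $S_r(\UU)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $S=S_r(N)$, and let $H$ act coordinatewise on the compact space $S^S$. The orbit closure of the identity map contains a minimal closed invariant set. Fix a map $u:S \to S$ in this set, and an ultrafilter $\mathcal{U}$ on $H$ such that $u(q)=\lim_{h \to \mathcal{U}} hq$ for all $q \in S$.

For any $q,q' \in S$, the pair $(u(q),u(q'))$ belongs to a minimal closed invariant subset of $S \times S$. As $S \times S$ is a factor of $S_{2r}(N)$, Lemma \ref{le:Closures} shows that there are finitely many such minimal sets. Those not contained in the diagonal are disjoint from it, and their union is compact. So there is a finite $A \subseteq N$ such that the two coordinates of any pair in this union differ over $A$. Distinct values of $u$ therefore differ over $A$, and the range of $u$ is finite.

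Let $\pp$ be the limit along $\mathcal{U}$ of the types of $(h^{-1}c)_{c \in N}$ over $\UU$. Then (1) holds. For $c \in N^r$, and $b \in \UU^r$, the formula $\varphi(h^{-1}c,b)$ holds if and only if $\varphi(c,y) \in h\tp(b/N)$. Hence
\[ \varphi(x_c,b) \in \pp \iff \varphi(c,y) \in u(\tp(b/N)). \]
Thus $\pp_c$ is determined by specifying which atomic formulas $\varphi(c,y)$ belong to each of the finitely many types in the range of $u$. This gives (2).
\end{proof}

We also need Fact \ref{fa:FC} in a form where the outer parts of the sequence are finite.

\begin{lemma}
\label{le:FC}
For every formula $\varphi(x,y)$ there is $\ell \geq 1$ with the following property. Suppose that $I_1+J+I_3$ is indiscernible, $I_1$ and $I_3$ have length $\ell$, and $I_1+I_3$ is indiscernible over $b$, with all its terms satisfying $\varphi(x,b)$. Then all but finitely many terms of $J$ satisfy $\varphi(x,b)$.
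\end{lemma}

\begin{proof}
Otherwise, compactness yields a tuple $b$, and an indiscernible sequence $I_1+J+I_3$ with all three parts ordered like $\QQ$, such that $I_1+I_3$ is indiscernible over $b$, its terms satisfy $\varphi(x,b)$, and no term of $J$ does. Split $I_1$ into two infinite intervals $I_1'+I_1''$. Then $I_1'+(I_1''+J)+I_3$ contradicts Fact \ref{fa:FC}.
\end{proof}

Clearly, any larger $\ell$ works as well.

\begin{proposition}
\label{pr:Three}
If $P_1 \perp P_2 \perp P_3$, then $\Gamma_Y \subseteq \Gamma_{P_3}\Gamma_{P_2}\Gamma_{P_1}$ for some finite $Y$.
\end{proposition}

\begin{proof}
Put $B=P_1^r \cup P_3^r$. The tuples in $B$ realize finitely many types over $P_2$. Let $\beta$ be the concatenation of a finite set of representatives of these types, and for $b \in B$, let $b^*$ be the representative with $b \equiv_{P_2} b^*$.

We first replace $P_2$ with a more symmetric model. Apply Lemma \ref{le:Oligo} to $q=\tp(\beta/P_2)$ to get $q'$, and write $q'=\lim_j g_jq$, where $g_j \in \Aut(P_2)$. Let $\iota:P_2 \to \UU$ be an elementary embedding whose type over $P_1 \cup P_3$ is an accumulation point of the types of the maps $g_j^{-1}$, and put $N=\iota(P_2)$. Then $\tp(\beta/N)=\iota q'$, and $b \equiv_N b^*$ for all $b \in B$. Therefore the stabilizer $H$ of $\tp(\beta/N)$ in $\Aut(N)$ is oligomorphic, and it preserves $\tp(b/N)$ for every $b \in B$. Since $q$ lies in the orbit closure of $q'$, for every finite tuple $e$ in $P_2$ there is a tuple $\tilde e$ in $N$ with $\tilde e \equiv_\beta e$. Passing through the representatives, we get
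\begin{equation}
\label{eq:Copy}
(\tilde e,b) \equiv (e,b) \quad \text{for all } b \in B.
\end{equation}

Let $\pp$ be given by Lemma \ref{le:Type} for $N$ and $H$. It is finitely satisfiable in $N$, so it is invariant over $N$. Take a Morley sequence of $\pp$ over $N \cup P_1 \cup P_3$, indexed by $\QQ$. For a tuple $c$ in $N$, denote by $c^t$ the corresponding tuple in the $t$-th term of this sequence. By Lemma \ref{le:Type}(1), and the choice of $H$,
\begin{equation}
\label{eq:Morley}
(c^t,b) \equiv (c,b) \quad \text{for all } b \in B, \ t \in \QQ.
\end{equation}
By Lemma \ref{le:Type}(2), there is a finite $F \subseteq N$ such that for every $c \in N^r$ there is $\hat c \in F^r$ with $\pp_{\hat c}=\pp_c$. Let $\ell$ be as in Lemma \ref{le:FC} for each of the finitely many formulas $\varphi(x,y)$, $|x|=|y|=r$, that isolate complete types. Put
\[ Y=\{a^t: a \in F, \ t \in \{\pm 1,\ldots,\pm\ell\}\}. \]

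\emph{Claim.} If $c \in N^r$, $b \in B$, and $b' \equiv_Y b$, then $(c^t,b') \equiv (c,b)$ for all but finitely many rationals $t \in (-1,1)$.

Indeed, consider the sequences
\[ I_1=(\hat c^{\,-\ell},\ldots,\hat c^{\,-1}), \qquad J=(c^t)_{-1<t<1}, \qquad I_3=(\hat c^{\,1},\ldots,\hat c^{\,\ell}). \]
As $\pp_{\hat c}=\pp_c$, their concatenation is a Morley sequence of $\pp_c$ over $N \cup P_1 \cup P_3$, and so it is indiscernible over $b$. The terms of $I_1+I_3$ are tuples from $Y$, so $I_1+I_3$ is indiscernible over $b'$. By \eqref{eq:Morley},
\[ (\hat c^{\,1},b') \equiv (\hat c^{\,1},b) \equiv (c^1,b) \equiv (c,b). \]
The claim follows from Lemma \ref{le:FC}, applied to the formula isolating $\tp(c,b)$.

Now fix $g \in \Gamma_Y$. Let $e$, $b_1$, $b_3$ be finite tuples in $P_2$, $P_1$, $P_3$, respectively. Apply the claim to all $r$-tuples $c$ from $\tilde e$, with $b'=gb$ for the $r$-tuples $b$ from $b_1$, and with $b'=b$ for the $r$-tuples $b$ from $b_3$. Together with \eqref{eq:Copy}, it shows that for all but finitely many $t \in (-1,1)$,
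\[ (\tilde e^{\,t},gb_1) \equiv (e,b_1) \quad \text{and} \quad (\tilde e^{\,t},b_3) \equiv (e,b_3). \]
By compactness, there is an embedding $z:P_2 \to \UU$ such that
\[ (zP_2,gP_1) \equiv (P_2,P_1) \quad \text{and} \quad (zP_2,P_3) \equiv (P_2,P_3). \]
By the second condition, $z$ extends to some $g_3 \in \Gamma_{P_3}$. By the first one, $(P_2,g_3^{-1}gP_1) \equiv (P_2,P_1)$, so some $g_2 \in \Gamma_{P_2}$ agrees with $g_3^{-1}g$ on $P_1$. Then $g_1=g_2^{-1}g_3^{-1}g$ belongs to $\Gamma_{P_1}$, and $g=g_3g_2g_1$.
\end{proof}

\begin{theorem}
\label{th:Main}
Let $M$ be a countable homogenizable NIP structure. Then $\Aut(M)$ has the small index property, is Steinhaus with exponent $120$, and has the automatic continuity property.
\end{theorem}

\begin{proof}
We can assume that $M$ is infinite, and ultrahomogeneous in a finite relational language. By Corollary \ref{co:Criterion}, it is enough to check that $\perp$ is a transversality relation of length $3$. Condition (T2) is Proposition \ref{pr:Three}.

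For (T1), let $N,N'$ be models containing a finite set $X$. The group $H=\Aut(N)_X$ is oligomorphic. Let $\pp$ be given by Lemma \ref{le:Type}, and let $N''$ be the model enumerated by a realization of the restriction of $\pp$ to $N$. Then $X \subseteq N''$ by Lemma \ref{le:Type}(1), and $N \perp N''$ by Lemma \ref{le:Type}(2). By $\omega$-categoricity, $N'$ and $N''$ are isomorphic over $X$, so $N''=\alpha N'$ for some $\alpha \in \Gamma_X$.
\end{proof}

\begin{corollary}
Let $M$ be a countable homogenizable NIP structure. Then $\Aut(M)$ has a unique Polish group topology. If $M'$ is a countable $\omega$-categorical structure, and $\Aut(M')$ is isomorphic to $\Aut(M)$ as an abstract group, then $M$ and $M'$ are bi-interpretable.
\end{corollary}

\begin{proof}
An isomorphism from $\Aut(M)$ onto a Polish group is continuous by Theorem \ref{th:Main}, and so it is a homeomorphism by the open mapping theorem. Countable $\omega$-categorical structures with topologically isomorphic automorphism groups are bi-interpretable \cite{AZ}.
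\end{proof}

\subsection{Examples}
For an ultrahomogeneous structure in a finite relational language, NIP has to be checked only for atomic formulas. Thus Theorem \ref{th:Main} applies to the \fra{}limits of finite sets carrying any fixed number of unrelated linear and circular orders. It also applies to the dense local order, the dense meet-tree, and the homogeneous $C$- and $D$-relations.

Among the groups studied in \cite{Ma}, it applies to the automorphism group of the universal ordered boron tree, and to the group of order- and ball-preserving bijections of the infinitely branching ordered rational ultrametric Urysohn space. The latter is the automorphism group of the homogeneous structure given by the ordering and the ternary relation $d(x,y)<d(y,z)$. By \cite{KM,Ma}, neither group has a comeager conjugacy class of pairs.

The hypothesis of Corollary \ref{co:Criterion} mentions neither NIP nor the language, so it is natural to test it elsewhere. Our verification uses the bound on arities to get a single finite set $F$ in Proposition \ref{pr:Three}, and it does not cover reducts that fail to be homogenizable.

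\medskip
\noindent\textbf{Question:} Does every first-order reduct of a homogenizable NIP structure have the small index property?

\end{document}
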